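\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Stochastic homogenization of Perron's extremal solutions]{Stochastic homogenization of Perron's extremal solutions in the Bernoulli one-phase problem}
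\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove almost sure homogenization of the Perron extremal solutions of the one-phase Bernoulli problem in a Poisson field of defects. The result holds in every dimension and needs no convexity. For generic data, smallest supersolutions converge to the smallest supersolution of a Bernoulli problem with a deterministic advancing slope, and largest subsolutions converge to the largest subsolution of a problem with a deterministic receding slope. Both slopes are continuous functions of the normal, in contrast with periodic media. We also show that the two slopes lie strictly on opposite sides of the slope selected by energy minimizers, unless the medium is constant. Thus arbitrarily weak disorder produces contact angle hysteresis.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{s.intro}

Let $d\ge2$ and let $Q$ be a positive stationary random field on $\R^d$. This paper concerns the limit $\ep\to0$ in the Bernoulli one-phase problem
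\begin{equation}\label{e.ep}
\begin{cases}
\Delta u=0&\hbox{in }\{u>0\},\\
|\nabla u|=Q(x/\ep)&\hbox{on }\partial\{u>0\}.
\end{cases}
\end{equation}
For $d=2$ this is the small slope model of a liquid drop on a chemically heterogeneous surface. The free boundary is the contact line and $Q$ is the local contact angle.

Minimizers of the associated Alt--Caffarelli energy \cite{AC} only feel the average of $Q^2$, and their limits have slope $(\EE Q^2)^{1/2}$. A real drop is caught in metastable states. It shows one apparent angle when it advances and a smaller one when it recedes \cite{JdG,RJ}. These two regimes are described by Perron's extremal solutions of \eqref{e.ep}, the smallest supersolution and the largest subsolution. Abedin, Feldman and Stinson \cite{AFS} recently obtained the extremal solutions from monotone parabolic flows and showed that they have some variational structure. They are not energy minimizers, however, and $\Gamma$-convergence does not determine their limits.

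The homogenization of non-minimizing solutions has so far been studied in periodic media. Caffarelli and Lee \cite{CL} and Kim \cite{Kim} showed that the limiting slopes range over a \emph{pinning interval} which depends on the normal direction; see \cite{CM} for the capillarity problem. Feldman \cite{F} found that the endpoints of this interval can be discontinuous at rational directions, which creates facets, as in the lattice model of Feldman and Smart \cite{FS}. Feldman and Kim \cite{FK} studied the interval for dilute defects. To our knowledge, even in periodic media the limit of the extremal solutions of \eqref{e.ep} has been identified only under convexity assumptions.

Less is known in random media. Mellet and Nolen \cite{MN} homogenized energy minimizing drops. For related graph models of interfaces, percolation arguments give stationary supersolutions at some positive driving force \cite{DDS,DST,DJS}, but these constructions do not reach the threshold or produce an effective equation. We know of no earlier homogenization theorem for the extremal solutions of \eqref{e.ep} in a random medium.

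We prove such a theorem for the Boolean model of randomly placed defects. Fix $\Lambda,\lambda>0$. Let $\mathcal K$ be the compact set of $\Lambda$-Lipschitz functions $\rho:\R^d\to[0,1]$ which vanish outside $B_1$, and let $\mu$ be any Borel probability measure on $\mathcal K$. Let $\{(X_i,\rho_i)\}$ be a Poisson process on $\R^d\times\mathcal K$ with intensity $\lambda\,dx\otimes\mu$, and set
\begin{equation}\label{e.medium}
Q(x):=F(M(x)),\qquad M(x):=\sup_i\rho_i(x-X_i),
\end{equation}
where $F:\R\to(0,\infty)$ is Lipschitz and either nondecreasing or nonincreasing. The defects thus have random shapes and strengths. They need not be isotropic, dilute, weak or strong. We write $Q_{\min}$ and $Q_{\max}$ for the essential infimum and supremum of $Q(0)$.

The effective problems have the form
\begin{equation}\label{e.eff}
\begin{cases}
\Delta u=0&\hbox{in }\{u>0\},\\
|\nabla u|=q(\nabla u/|\nabla u|)&\hbox{on }\partial\{u>0\},
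\end{cases}
\end{equation}
where $q$ is the \emph{advancing slope} $q^+$ or the \emph{receding slope} $q^-$. The terms used in our main theorem are defined in Section~\ref{s.concepts}.

\begin{theorem}\label{t.main}
Let $Q$ be given by \eqref{e.medium}. There are deterministic continuous functions $q^\pm:S^{d-1}\to[Q_{\min},Q_{\max}]$ and an event $\Omega_0$ of probability one on which the following holds.

Let $U$ be a bounded $C^2$ domain. Let $g$ be a smooth strict subsolution for the constant $Q_{\max}$ (resp.\ a smooth strict supersolution for the constant $Q_{\min}$) with $g>0$ on $\partial U$. For $a$ in a small open interval $I\ni0$ depending on $g$, let $u^\ep_a$ be the smallest supersolution of \eqref{e.ep} above $g+a$ (resp.\ the largest subsolution below $g+a$). Let $u_a$ be defined in the same way for \eqref{e.eff} with $q=q^+$ (resp.\ $q=q^-$). Then
\begin{enumerate}
\item the family $u_a^\ep$ is precompact in $C(\overline U)$, and each of its limit points as $\ep\to0$ lies between $u_b$ and $u_c$ whenever $b<a<c$;
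\item for all $a\in I$ outside a deterministic countable set, $u^\ep_a\to u_a$ uniformly on $\overline U$ as $\ep\to0$.
\end{enumerate}
\end{theorem}

The exceptional set consists of the jumps of the monotone family $a\mapsto u_a$. Such jumps reflect the lack of uniqueness for \eqref{e.eff}, and occur already for constant coefficients.

Theorem~\ref{t.main} follows from a local result, which describes all limits of supersolutions and all limits of subsolutions.

\begin{theorem}\label{t.local}
On $\Omega_0$ the following holds for every open set $D\subset\R^d$.
\begin{enumerate}
\item Let $\ep_j\to0$ and let $v_j\to v$ locally uniformly in $D$. If the $v_j$ are supersolutions of \eqref{e.ep} with $\ep=\ep_j$, then $v$ is a supersolution for $q^+$. If they are subsolutions, then $(v,E)$ is a relaxed subsolution for $q^-$, where $E=\limsup^*\{v_j>0\}$.
\item Let $D'\subset\subset D$ be open. If $v$ is a supersolution for $q^+$ in $D$, there are supersolutions $v^\ep$ of \eqref{e.ep} in $D'$ with $v^\ep\to v$ uniformly as $\ep\to0$. If $(v,E)$ is a relaxed subsolution for $q^-$ in $D$, there are subsolutions $v^\ep$ of \eqref{e.ep} in $D'$ with $v^\ep\to v$ uniformly and, for small $\ep$,
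\[E\cap D'\subset\{v^\ep>0\}\subset E+B_{o(1)}.\]
\end{enumerate}
\end{theorem}

Thus $[q^-(n),q^+(n)]$ is the pinning interval of the random medium. Intervals of this kind are the constitutive input of rate-independent droplet models \cite{FKP}. Our last theorem shows that the interval never collapses to a point.

\begin{theorem}\label{t.hysteresis}
If $Q_{\min}<Q_{\max}$, then
\[\max_{S^{d-1}}q^-<\big(\EE\,Q(0)^2\big)^{1/2}<\min_{S^{d-1}}q^+.\]
\end{theorem}

For $d=2$ this confirms, in the model \eqref{e.medium}, the prediction of Robbins and Joanny \cite{RJ} that weak heterogeneities cause hysteresis collectively.

In isotropic media the limits belong to the class studied in \cite{AFS}.

\begin{corollary}\label{c.isotropic}
If $\mu$ is rotation invariant, then $q^\pm$ are constants, and the limits in Theorem~\ref{t.main}(ii) are viscosity and inner variational solutions of the Bernoulli problem with slope $q^\pm$. If moreover $d=2$, the limit of the largest subsolutions is a classical solution.
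\end{corollary}

\begin{proof}
The law of $Q$ is rotation invariant, so $q^\pm$ are constant by their definition \eqref{e.qdef}. The function $g+a$ is a smooth strict subsolution for $q^+\le Q_{\max}$ (resp.\ supersolution for $q^-\ge Q_{\min}$). Hence \cite[Theorem 1.1 and Corollary 1.2]{AFS} apply to $u_a$.
\end{proof}

\begin{remark}
The Poisson structure and the monotonicity of $F$ are used in an essential way in Section~\ref{s.slopes}. We do not treat general stationary media or random checkerboards, and we obtain no rate of convergence.
\end{remark}

\subsection{Strategy of the proof}

We define $q^\pm$ through the existence of nearly planar supersolutions and subsolutions in large balls, with high probability, along \emph{some} sequence of scales. No subadditive quantity is used. Three steps then lead to Theorem~\ref{t.local}.

First, if a slope is not attained in this sense, then the probability of attaining it decays like a power of the scale. This is a sharp threshold statement. We prove it with Talagrand's inequality \cite{T} and the symmetry argument of Friedgut and Kalai \cite{FrK}, placed on a torus as in Bollob\'as and Riordan \cite{BR}. The argument changes the intensity $\lambda$ slightly, and a small dilation restores it.

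Second, planar supersolutions have to be bent. Minima of planar supersolutions only produce convex positivity sets, and this is the main obstacle to a non-convex theory. Our key observation is that a M\"obius map close to the identity preserves harmonic functions exactly, through the Kelvin transform, and preserves the law of the medium up to a small uniform error. It turns a planar supersolution into one whose zero set is curved like a ball. We call the result a \emph{cap}. Caps can be glued along an arbitrary free boundary. This symmetry has no counterpart in periodic media. A related use of conformal maps for Poisson models appears in Benjamini and Schramm \cite{BS}.

Third, a renormalization shows that if caps are likely at one scale, then they are overwhelmingly likely at all large scales. The general plan of describing the limit of a least supersolution through the local barriers that the microscopic model admits is in the spirit of Pegden and Smart \cite{PS}.

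For Theorem~\ref{t.hysteresis} we use rare thin shells of defects. We minimize a modified energy which charges a fee for crossing each shell. The fee shifts the effective slope, while the minimizer remains a supersolution, or a subsolution, of the original problem.

\subsection{Notation and conventions}

We set $B_r=B_r(0)$ and $s_+=\max(s,0)$. For sets $E_j\subset D$, $\limsup^*E_j$ is the set of all points of $D$ which are subsequential limits of points $x_j\in E_j$.

The two cases are treated together. \emph{A barrier is a supersolution when upper signs are read, and a subsolution when lower signs are read.} Unless another coefficient is named, barriers refer to $Q$, that is, to \eqref{e.ep} with $\ep=1$.

The field $Q$ is stationary and Lipschitz, and almost surely $Q_{\min}\le Q\le Q_{\max}$ everywhere. Its restrictions to two sets at distance more than $2$ are independent. Constants $c,C>0$ may change between occurrences and never depend on the scales $L,R,\ep$.

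\section{Solution concepts}\label{s.concepts}

\subsection{Viscosity solutions}

Let $D\subset\R^d$ be open and let $A(x,n)$ be continuous and positive on $D\times S^{d-1}$. The following definition covers both \eqref{e.ep} and \eqref{e.eff}. It agrees with that of \cite{AFS} when $A$ is independent of $n$. Test functions are smooth and touching is local.

\begin{definition}
Let $v\in C(D)$ be non-negative.
\begin{enumerate}
\item $v$ is a \emph{supersolution} for $A$ if, whenever $\varphi$ touches $v$ from below at $x$ and $\Delta\varphi(x)>0$, we have $v(x)=0$ and $\nabla\varphi(x)=\beta n$ with $|n|=1$ and $0\le\beta\le A(x,n)$.
\item Let $E\supset\{v>0\}$ be closed in $D$. The pair $(v,E)$ is a \emph{relaxed subsolution} for $A$ if, whenever $\varphi$ touches $v|_E$ from above at $x\in E$ and $\Delta\varphi(x)<0$, we have $v(x)=0$ and $\nabla\varphi(x)=\beta n$ with $|n|=1$ and $\beta\ge A(x,n)$.
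\item $v$ is a \emph{subsolution} if (ii) holds with $E=\overline{\{v>0\}}\cap D$.
\end{enumerate}
\end{definition}

Supersolutions are superharmonic in $\{v>0\}$, and relaxed subsolutions are subharmonic in $D$. A finite minimum of supersolutions is a supersolution, and a finite maximum of subsolutions is a subsolution. If $v$ is a barrier for $A$ and $\theta>0$, then $\theta v$ is a barrier for every $A'$ with $\pm(A'-\theta A)\ge0$.

We also use stability for a constant coefficient \cite[Lemma 2.5]{AFS}. Locally uniform limits of supersolutions are supersolutions. If subsolutions $v_j$ converge locally uniformly to $v$, then $(v,\limsup^*\{v_j>0\})$ is a relaxed subsolution.

The next lemma is a version of \cite[Lemma 11.17]{CS} which does not assume harmonicity. It is proved in Appendix~\ref{s.appendix}. Let $G$ be an open ball or the exterior of a closed ball, let $x_0\in\partial G\cap D$, and let $n$ be the inner normal of $G$ at $x_0$. Let $h$ be the radial harmonic function with $h=0$ on $\partial G$ and $\nabla h(x_0)=n$.

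\begin{lemma}\label{l.expansion}
Suppose that $v(x_0)=0$.
\begin{enumerate}
\item If $v$ is a supersolution for $A$ and $v>0$ in $G$ near $x_0$, then $\alpha:=\liminf_{G\ni y\to x_0}v/h$ satisfies $\alpha\le A(x_0,n)$.
\item If $(v,E)$ is a relaxed subsolution for $A$, $x_0\in E$, and $E\subset\overline G$ near $x_0$, then $\alpha:=\limsup_{G\ni y\to x_0}v/h$ satisfies $A(x_0,n)\le\alpha<\infty$.
\end{enumerate}
In both cases $v(x_0+ty)/t\to\alpha\,n\cdot y$ as $t\to0$, in measure on compact subsets of $\{n\cdot y>0\}$.
\end{lemma}

\subsection{Perron's extremal solutions}\label{s.perron}

As in \cite{AFS}, a function $g\in C^2(\overline U)$ is a \emph{smooth strict subsolution} for a constant $q$ if there are $a_0,\delta_0\in(0,\frac12]$ such that $\Delta g\ge\delta_0$ in $\{g>-a_0\}$ and $|\nabla g|^2\ge(1+\delta_0)q^2$ in $\{|g|\le a_0\}$. For a \emph{smooth strict supersolution} these inequalities become $\Delta g\le-\delta_0$ and $|\nabla g|^2\le(1-\delta_0)q^2$.

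The \emph{smallest supersolution above $g$} is the infimum of all $v\in C(\overline U)$ which are supersolutions in $U$ and satisfy $v\ge g_+$. The \emph{largest subsolution below $g$} is the supremum of all $v\in C(\overline U)$ which are subsolutions in $U$ and satisfy $v\le g_+$.

In Theorem~\ref{t.main} we take $I=(-a_*,a_*)$ with $a_*=\frac12\min\{a_0,\min_{\partial U}g\}$. By \cite[Lemma 2.6]{AFS}, $u_a^\ep$ belongs to $C(\overline U)$, equals $g+a$ on $\partial U$, and is both a supersolution and a subsolution of \eqref{e.ep}. Such solutions satisfy interior Lipschitz bounds which depend only on $Q_{\max}$, $\sup u_a^\ep$ and the distance to $\partial U$; see \cite[Lemma 11.19]{CS}.

\subsection{Caps}

\begin{definition}\label{d.cap}
Let $p\ne0$, $\sigma\in(0,1)$ and $L>0$. A \emph{$(p,\sigma)$-cap} of radius $L$ at $x$ is a barrier $w$ in $B_{2L}(x)$ such that
\begin{align*}
(+)\qquad&w=0\hbox{ in }B_{\sigma L}(x),&&w(y)\ge(p\cdot(y-x)+\sigma L)_+\ \hbox{ for }L\le|y-x|<2L;\\
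(-)\qquad&w>0\hbox{ in }B_{\sigma L}(x),&&w(y)\le(p\cdot(y-x)-\sigma L)_+\ \hbox{ for }L\le|y-x|<2L.
\end{align*}
The point $x$ is \emph{$(p,\sigma,L)$-good} if there is a $(p,\sigma')$-cap of radius $L$ at $x$ for some $\sigma'>\sigma$.
\end{definition}

Directly from the definition,
\begin{equation}\label{e.cap-perturb}
\hbox{a $(p,\sigma)$-cap is a $(p',\sigma')$-cap whenever }0<\sigma'\le\sigma-2|p-p'|.
\end{equation}
By multiplying a cap by constants close to $1$, we see that goodness of $x$ is an open condition on $Q|_{B_{2L}(x)}$ in the uniform norm. In particular it is an event.

The next three lemmas are deterministic and hold for any coefficient $A$. The first says that caps repair the free boundary condition of a function $V$.

\begin{lemma}[Gluing]\label{l.glue}
Let $D'\subset\subset D$ and $O\subset D$ be open, and let $V\in C(D)$ be non-negative. In case $(+)$ assume that $O=\{V>0\}$ and $V$ is superharmonic in $O$. In case $(-)$ assume that $O\supset\{V>0\}$ and $V$ is subharmonic. Let $w_j$ be finitely many $(p_j,\sigma_j)$-caps of radius $L_j$ at $x_j$, with $B_{2L_j}(x_j)\subset D$. Suppose that the balls $B_{\sigma_jL_j}(x_j)$ cover $\partial O\cap\overline{D'}$ and that
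\begin{equation}\label{e.glue}
\pm V(y)\le\pm\big(p_j\cdot(y-x_j)\pm\sigma_jL_j\big)_+\quad\hbox{in }B_{2L_j}(x_j).
\end{equation}
Let $\ell>0$ satisfy $\ell\ge(|p_j|+1)L_j$ for all $j$. Then there is a barrier $W$ in $D'$ with
\[|W-V|\le\ell\quad\hbox{and}\quad\{W>0\}\subset O\cup\bigcup_jB_{L_j}(x_j).\]
In case $(-)$ we also have $W>0$ in $O\cap D'$.
\end{lemma}

\begin{proof}
In case $(+)$ let $W(y)$ be the minimum of $V(y)$ and of those $w_j(y)$ which are defined. By \eqref{e.glue}, $w_j\ge V$ outside $B_{L_j}(x_j)$. So $W$ is locally the minimum of $V$ and some of the caps. The function $V$ is a supersolution away from $\partial O$, and $W$ vanishes near each point of $\partial O\cap D'$. Hence $W$ is a supersolution in $D'$. It equals $V$ outside the balls $B_{L_j}(x_j)$, and $0\le W\le V\le\ell$ inside them.

In case $(-)$ choose $\kappa\in(0,\ell)$ so small that each point of the compact set $\partial O\cap\overline{D'}$ has a neighborhood in which some $w_j$ exceeds $\kappa$. The function $\tilde V=\max(V,\kappa\one_O)$ is a subsolution away from $\partial O$, since it is positive and subharmonic in $O$ and vanishes outside $O$. Let $W$ be the maximum of $\tilde V$ and the caps. As before, $w_j\le V$ outside $B_{L_j}(x_j)$. Near each point of $\partial O\cap D'$ some cap exceeds $\tilde V$. Hence $W$ is continuous and is a subsolution in $D'$. Finally, $w_j\le|p_j|L_j$ in $B_{L_j}(x_j)$ by the maximum principle.
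\end{proof}

In the rest of this section we fix $N\ge1$, and constants depend only on $d$ and $N$. Define the lattice $\mathcal Z(\sigma,L):=\frac{\sigma L}{Nd}\Z^d$.

\begin{lemma}\label{l.smooth-glue}
Let $\Psi$ be harmonic in $B_{4R}$ with $|\nabla\Psi|\le N$, and let $L\le R/2$. Suppose that every $x\in\mathcal Z(\sigma,L)\cap B_{3R}$ with $|\Psi(x)|\le\sigma L/2$ is $(p_x,\sigma,L)$-good, for some $p_x$ with $|\nabla\Psi-p_x|\le\sigma/4$ in $B_{2L}(x)$. Then there is a barrier $W$ in $B_{2R}$ with
\[(\Psi-CL)_+\le W\le(\Psi+CL)_+.\]
\end{lemma}

\begin{proof}
Every zero of $\Psi$ in $\overline B_{2R}$ is within distance $\sigma L/(2N)$ of such a point $x$. Moreover $|\Psi(y)-p_x\cdot(y-x)|\le\sigma L$ in $B_{2L}(x)$. Apply Lemma~\ref{l.glue} with $V=\Psi_+$ and $O=\{\Psi>0\}$, and note that $|\Psi|\le CL$ in each of the balls $B_L(x)$.
\end{proof}

Conversely, a barrier close to a suitable harmonic polynomial is a cap. For $p\ne0$ and $n=p/|p|$ put
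\begin{equation}\label{e.Psi}
H(y):=n\cdot y+\frac{|y|^2-d(n\cdot y)^2}{2d}-\frac1{4d},\qquad\Psi_{p,\tau,R}(y):=p\cdot y\pm\tau R\,H(y/R).
\end{equation}
These functions are harmonic, and $|\nabla\Psi_{p,\tau,R}-p|\le C_1\tau$ in $B_{4R}$ with $C_1=C_1(d)$.

\begin{lemma}\label{l.shape}
There is $c_1\in(0,1)$ with the following property. Let $N^{-1}\le|p|\le N$, $0<\tau\le c_1$ and $\Psi=\Psi_{p,\tau,R}$. If $W$ is a barrier in $B_{2R}$ with $(\Psi-c_1\tau R)_+\le W\le(\Psi+c_1\tau R)_+$, then $W$ is a $(p,c_1\tau)$-cap of radius $R$ at $0$.
\end{lemma}

\begin{proof}
By scaling take $R=1$. We have $H(0)=-\frac1{4d}$, and $H\ge\frac1{4d}$ on $\{1\le|y|\le2,\ n\cdot y\ge0\}$. So there is $b=b(d)>0$ such that $H\le-b$ in $B_b$ and $H\ge b$ on $\{1\le|y|\le2,\ n\cdot y\ge-b\}$.

Let $c_1$ be small. In $B_{c_1\tau}$ we have $\pm\Psi\le(Nc_1-b)\tau<-c_1\tau$, which gives the first condition of Definition~\ref{d.cap}. At points of the annulus with $n\cdot y\ge-b$ we have $\pm(\Psi-p\cdot y)\ge2c_1\tau$, which gives the second. At the other points of the annulus $p\cdot y\le-b/N$. There both $p\cdot y+c_1\tau$ and $\Psi+c_1\tau$ are negative, and the second condition is trivial.
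\end{proof}

\section{The effective slopes}\label{s.slopes}

\subsection{Flat barriers}

For $p\ne0$ and $\eta,L>0$, let $\cA^\pm(p,\eta,L)$ be the set of positive continuous coefficients which admit a barrier $v$ in $B_L$ with
\begin{equation}\label{e.flat}
(p\cdot x-\eta'L)_+\le v(x)\le(p\cdot x+\eta'L)_+\quad\hbox{in }B_L,\quad\hbox{for some }\eta'\in(0,\eta).
\end{equation}
This set is open for the uniform norm on $B_L$, and it is monotone in the coefficient. We abbreviate $\PP(Q\in\cA^\pm(p,\eta,L))$ to $\PP(\cA^\pm(p,\eta,L))$ and define
\[\cP^\pm:=\Big\{p\ne0:\ \limsup_{L\to\infty}\PP(\cA^\pm(p,\eta,L))=1\ \hbox{ for every }\eta>0\Big\}.\]

Since $\cA^\pm(p',\eta,L)\subset\cA^\pm(p,\eta+|p-p'|,L)$, the sets $\cP^\pm$ are closed in $\R^d\setminus\{0\}$. Multiplying barriers by constants shows that $\theta\cP^+\subset\cP^+$ for $0<\theta\le1$ and $\theta\cP^-\subset\cP^-$ for $\theta\ge1$. The barriers $(p\cdot x)_+$, together with stability for the constants $Q_{\max}$ and $Q_{\min}$, give
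\[\{0<|p|\le Q_{\min}\}\subset\cP^+\subset\{|p|\le Q_{\max}\},\qquad\{|p|\ge Q_{\max}\}\subset\cP^-\subset\{|p|\ge Q_{\min}\}.\]
We can therefore define
\begin{equation}\label{e.qdef}
q^+(n):=\max\{\alpha>0:\alpha n\in\cP^+\},\qquad q^-(n):=\min\{\alpha>0:\alpha n\in\cP^-\}.
\end{equation}
Both functions take values in $[Q_{\min},Q_{\max}]$. The function $q^+$ is upper semicontinuous and $q^-$ is lower semicontinuous. The strictly admissible slopes are
\[\cO^+:=\{\alpha n:\ n\in S^{d-1},\ 0<\alpha<q^+(n)\},\qquad\cO^-:=\{\alpha n:\ n\in S^{d-1},\ \alpha>q^-(n)\}.\]

\subsection{A sharp threshold}

\begin{proposition}\label{p.threshold}
If $p\ne0$ and $p\notin\cP^\pm$, there are $\eta,\gamma>0$ such that $\PP(\cA^\pm(p,\eta,L))\le L^{-\gamma}$ for all large $L$.
\end{proposition}

We use three classical facts about finitely many independent bits, each equal to $1$ with probability $\pi$. Let $\mathcal H$ be an increasing event, let $f(\pi)$ be its probability, and let $I_i$ be the probability that bit $i$ is pivotal for $\mathcal H$. Russo's formula states that $f'=\sum_iI_i$. Harris' inequality states that increasing events are positively correlated, as are decreasing events; see \cite[Chapter 2]{G} for both. Talagrand's inequality \cite{T} implies that
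\begin{equation}\label{e.talagrand}
\sum_iI_i\ge c\,f(1-f)\log\frac1{\max_iI_i},
\end{equation}
where $c>0$ is uniform for $\pi$ in compact subsets of $(0,1)$ and does not depend on the number of bits.

\begin{proof}[Proof of Proposition~\ref{p.threshold}]
Choose $\eta\in(0,1)$ such that
\begin{equation}\label{e.not-one}
\limsup_{L\to\infty}\PP(\cA^\pm(p,3\eta,L))<1.
\end{equation}
There is $\delta\in(0,\frac12)$, independent of $L$, with the following property. If $Q_1\in\cA^\pm(p,\eta,L)$, $|z|\le\delta L$, $|\kappa-1|\le\delta$ and $Q_2\ge Q_{\min}$, then
\begin{equation}\label{e.robust}
\sup_{x\in B_{L/2}}|Q_2(x)-Q_1(\kappa x+z)|\le\delta\quad\Longrightarrow\quad Q_2\in\cA^\pm(p,3\eta,L/2).
\end{equation}
Indeed, if $v$ is a barrier for $Q_1$ as in \eqref{e.flat}, then $(1\mp C\delta)\kappa^{-1}v(\kappa x+z)$ is the required barrier for $Q_2$.

The event $\{F(M)\in\cA^\pm(p,\eta,L)\}$ is monotone in $M$. We treat the increasing case and indicate the changes for the decreasing case at the end. Let $s>0$ be small in terms of $\delta$.

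\emph{Step 1: Discretization.} By compactness of $\mathcal K$, we can partition $[0,1)^d\times\mathcal K$, up to a null set, into Borel sets $S_1,\dots,S_J$ of $dx\otimes\mu$-measures $m_j>0$ such that the functions $\rho(\cdot-y)$ with $(y,\rho)\in S_j$ are uniformly within $s$ of one of them, say $f_j$. For $z\in\Z^d$ let $\xi_{z,j}$ be the indicator of the event that $(X_i-z,\rho_i)\in S_j$ for some $i$. These are independent Bernoulli variables with parameters $1-e^{-\lambda m_j}$. The field
\[\hat M:=\max_{z,j}\ \xi_{z,j}\,f_j(\cdot-z)\]
satisfies $|\hat M-M|\le s$. For $z\in\Z^d$ consider the increasing event
\[\mathcal G_z:=\big\{F(\hat M(\cdot-z)+s)\in\cA^\pm(p,\eta,L)\big\}.\]
Then $\{Q\in\cA^\pm(p,\eta,L)\}\subset\mathcal G_0$.

To obtain identically distributed bits, choose $m>0$ and positive integers $n_j$ with $e^{-s}\le n_jm/m_j\le e^s$. Let $\nu_t$ be the law under which each $\xi_{z,j}$ is the maximum of $n_j$ bits, all bits being independent with parameter $\pi(t)=1-\exp(-\lambda e^tm)$. As laws of $\xi$, $\nu_s$ stochastically dominates the Poisson model with intensity $\lambda$, and $\nu_{2s}$ is dominated by the Poisson model with intensity $\lambda e^{3s}$.

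\emph{Step 2: Symmetrization.} Put the bits on the torus $\mathbb T=(\Z/K\Z)^d$, where $K=\lceil4L\rceil$, and extend them periodically. Let
\[\mathcal H:=\bigcup_{z\in\mathbb T}\mathcal G_z,\qquad\mathcal H_0:=\bigcup_{z\in\Z^d,\ |z|\le\delta L}\mathcal G_z.\]
For large $L$, the events $\mathcal G_0$ and $\mathcal H_0$ depend only on sites in $B_{2L}$, so they have the same probabilities on $\mathbb T$ as on $\Z^d$.

The event $\mathcal H$ is translation invariant, so $\sum_iI_i\ge K^d\max_iI_i$. If $\max_iI_i\ge1/K$, this gives $\sum_iI_i\ge\log K$. Otherwise we apply \eqref{e.talagrand}. In both cases
\[f'\ge c\,f(1-f)\log L\quad\hbox{on }[\pi(s),\pi(2s)].\]
Hence $f/(1-f)$ grows by a factor of at least $L^{2\gamma}$ across this interval, for some $\gamma>0$ independent of $L$.

Suppose now that $\PP(\cA^\pm(p,\eta,L))>L^{-\gamma}$. Then $\nu_s(\mathcal H)\ge L^{-\gamma}$, and so $1-\nu_{2s}(\mathcal H)\le L^{-\gamma}$. The event $\mathcal H$ is a union of $k=k(\delta,d)$ translates of $\mathcal H_0$. Harris' inequality gives $(1-\nu_{2s}(\mathcal H_0))^k\le L^{-\gamma}$. Therefore $\mathcal H_0$ has probability at least $1-L^{-\gamma/k}$ in the Poisson model with intensity $\lambda e^{3s}$.

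\emph{Step 3: Dilation.} Let $\{(X_i,\rho_i)\}$ have intensity $\lambda e^{3s}$, with associated fields $M$ and $\hat M$, and set $\kappa=e^{-3s/d}$. The process $\{(X_i/\kappa,\rho_i)\}$ has intensity $\lambda$. Its field $M'$ satisfies $|M'(x)-M(\kappa x)|\le Cs$, because $|\rho(y)-\rho(\kappa y)|\le Cs$ for all $\rho\in\mathcal K$. Thus
\[\big|F(M'(x))-F(\hat M(\kappa x)+s)\big|\le Cs\le\delta.\]
By \eqref{e.robust}, $F(M')\in\cA^\pm(p,3\eta,L/2)$ on $\mathcal H_0$. Hence $\PP(\cA^\pm(p,3\eta,L/2))\ge1-L^{-\gamma/k}$. For large $L$ this contradicts \eqref{e.not-one}.

If the event is decreasing in $M$, the same proof applies with $\hat M-s$, $\nu_{-s}$, $\nu_{-2s}$, the intensity $\lambda e^{-3s}$, and $\kappa=e^{3s/d}$.
\end{proof}

\subsection{Bending by M\"obius maps}

We first show that the medium is almost invariant under maps whose derivative is close to the identity. Such a map may move points by macroscopic distances.

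\begin{lemma}\label{l.deform}
Let $S:B_r\to\R^d$ be smooth with $|DS-\mathrm{Id}|\le s$, where $s$ is small and $r>2$. For each choice of sign there are a constant $\kappa$ with $|\kappa-1|\le2s$, and a coupling of two copies $Q,Q'$ of the medium, such that
\[\pm\big(Q'(y)-Q(\kappa S(y))\big)\ge-Cs\quad\hbox{for }y\in B_{r-2}.\]
Here $C$ depends only on $\Lambda$ and the Lipschitz constant of $F$.
\end{lemma}

\begin{proof}
Let $\kappa$ be $(1+s)^{-1}$ or $(1-s)^{-1}$, and put $T=\kappa S$. This map is injective, and $|Ty-Ty'-(y-y')|\le Cs|y-y'|$. The pairs $(T^{-1}X_i,\rho_i)$ with $X_i\in T(B_r)$ form a Poisson process on $B_r\times\mathcal K$ with intensity $\lambda\det DT\,dy\otimes\mu$. Let $M_0$ be its field. For $y\in B_{r-2}$ we have $B_1(Ty)\subset T(B_2(y))$. Since the $\rho_i$ are Lipschitz and vanish outside $B_1$, it follows that $|M_0(y)-M(Ty)|\le Cs$.

If $\kappa=(1+s)^{-1}$ then $\det DT\le1$. Adding independent points gives a process of intensity $\lambda$, whose field satisfies $M'\ge M_0$. If $\kappa=(1-s)^{-1}$ then $\det DT\ge1$. Independent thinning gives a process of intensity $\lambda$ with $M'\le M_0$. In both cases we complete the process independently outside $B_r$, which does not affect $B_{r-2}$. Since $F$ is monotone, one of the two choices gives the required inequality for $Q'=F(M')$.
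\end{proof}

\begin{proposition}\label{p.bend}
For every $p\in\cO^\pm$ there is $\sigma>0$ such that
\[\limsup_{L\to\infty}\PP\big(0\hbox{ is }(p,\sigma,L)\hbox{-good}\big)=1.\]
\end{proposition}

\begin{proof}
Write $p=\theta\bar p$ with $\bar p\in\cP^\pm$ and $\pm(1-\theta)>0$, and let $n=p/|p|$. Let $s>0$ be small, depending on $\theta$. Put $b=\pm sn/L$ and consider the M\"obius map
\[S(y):=\frac{y+|y|^2b}{m(y)},\qquad m(y):=1+2b\cdot y+|b|^2|y|^2.\]
It is the translation by $b$ conjugated by the inversion $y\mapsto y/|y|^2$. Hence $mDS$ is an orthogonal matrix, and the Kelvin identity
\begin{equation}\label{e.kelvin}
\Delta\big(m^{-\frac{d-2}2}\varphi\circ S\big)=m^{-\frac{d+2}2}(\Delta\varphi)\circ S
\end{equation}
holds. In $B_{3L}$ we have $|m-1|+|DS-\mathrm{Id}|\le Cs$. Let $\kappa$, $Q$, $Q'$ be given by Lemma~\ref{l.deform} with $r=3L$, and let $T=\kappa S$. Then $T(B_{3L})\subset B_{4L}$.

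Suppose that $Q\in\cA^\pm(\bar p,\eta,4L)$, with barrier $v$. Define
\[w:=(1\mp C_2s)\,m^{-\frac{d-2}2}\,v\circ T.\]
The same formula puts the test functions for $v$ and for $w$ in one-to-one correspondence. It preserves the sign of the Laplacian by \eqref{e.kelvin}. At a zero of the test function, it multiplies the length of the gradient by
\[k:=(1\mp C_2s)\,\kappa\,m^{-d/2}.\]
For a large constant $C_2$, independent of $s$, we have $\pm(Q'-k\,Q\circ T)\ge0$ in $B_{3L-2}$. Thus $w$ is a barrier for $Q'$ in that ball. We fix $s$ so small that $\pm(k-\theta)\ge0$.

Since $\bar p\cdot T(y)=\kappa|\bar p|\,m^{-1}\psi(y)$ with $\psi(y):=n\cdot y\pm s|y|^2/L$, we can choose $\eta>0$, independent of $L$, so that \eqref{e.flat} gives
\begin{equation}\label{e.bent}
k|\bar p|\Big(\psi-\frac{sL}{32}\Big)_+\le w\le k|\bar p|\Big(\psi+\frac{sL}{32}\Big)_+.
\end{equation}
Let $x_0=\mp\frac18sLn$ and $z=y-x_0$. Then
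\[\psi(y)=n\cdot z\pm sL\Big(\frac{|y|^2}{L^2}-\frac18\Big).\]
If $|z|<sL/32$, then $\pm\psi<-sL/32$. So $w=0$ there in case $(+)$, and $w>0$ there in case $(-)$. If $L\le|z|<2L$, then $|y|^2\ge L^2/2$. Then \eqref{e.bent} and the choice of $s$ give
\[\pm w\ge\pm|p|\big(n\cdot z\pm sL/4\big)_+.\]
Hence, for large $L$, the point $x_0$ is $(p,\sigma,L)$-good for $Q'$ with $\sigma=s\min(1,|p|)/64$. By stationarity, $0$ is $(p,\sigma,L)$-good with probability at least $\PP(\cA^\pm(\bar p,\eta,4L))$. Since $\bar p\in\cP^\pm$, the proof is complete.
\end{proof}

\section{Caps at all large scales}\label{s.renormalization}

\subsection{Renormalization}

Proposition~\ref{p.bend} provides caps only along a sequence of scales. We now build large caps from small ones. An isolated bad region does no harm, because the free boundary of the large cap can be shifted to avoid it.

\begin{proposition}\label{p.caps}
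Every $p\in\cO^\pm$ is an interior point of $\cP^\pm$. Moreover there is $\sigma>0$ such that, for every $m$,
\[\PP\big(0\hbox{ is not }(p,\sigma,R)\hbox{-good}\big)\le R^{-m}\quad\hbox{for all large }R.\]
\end{proposition}

\begin{proof}
Choose $\sigma_0<\frac12\min(1,|p|)$ so that Proposition~\ref{p.bend} holds with $2\sigma_0$, and let $P=B_{\sigma_0/2}(p)$. Fix $N$ with $N^{-1}\le|p'|\le N-1$ for $p'\in P$. For $\sigma\le\sigma_0$ define
\[\beta(\sigma,L):=\sup_{p'\in P}\PP\big(0\hbox{ is not }(p',\sigma,L)\hbox{-good}\big).\]
By \eqref{e.cap-perturb}, $\liminf_{L\to\infty}\beta(\sigma_0,L)=0$. Let $c_2=\min\{c_1,1/(4C_1)\}$.

\emph{Step 1: One renormalization step.} We claim that there is $\theta=\theta(d,N)\in(0,\frac12)$ such that, for $\sigma\le\sigma_0$ and $L\ge1$,
\begin{equation}\label{e.recursion}
\beta\Big(\theta\sigma,\frac L{\theta\sigma}\Big)\le C\sigma^{-4d}\beta(\sigma,L)^2.
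\end{equation}
Fix $p'\in P$, and put $R=L/(\theta\sigma)$, $\tau=c_2\sigma$ and $\Psi=\Psi_{p',\tau,R}$. Then $|\nabla\Psi-p'|\le\sigma/4$ in $B_{4R}$. Call a point of $\mathcal Z(\sigma,L)\cap B_{3R}$ bad if it is not $(p',\sigma,L)$-good.

Suppose that the set of bad points is empty or has diameter at most $6L$. The values of $\Psi$ on this set lie in an interval of length $6NL$. So there is $t$ with $|t|\le8NL$ such that $|\Psi+t|>L$ at every bad point. Lemma~\ref{l.smooth-glue}, applied to $\Psi+t$, gives a barrier in $B_{2R}$ which lies between $(\Psi-CL)_+$ and $(\Psi+CL)_+$. If $\theta$ is small, then $CL=C\theta\sigma R\le c_1\tau R$ and $\theta\sigma<c_1\tau$. By Lemma~\ref{l.shape}, $0$ is $(p',\theta\sigma,R)$-good.

Thus, if $0$ is not $(p',\theta\sigma,R)$-good, there are two bad points at distance more than $6L$. The events that two such points are bad are independent. Since $\mathcal Z(\sigma,L)\cap B_{3R}$ has at most $C\sigma^{-2d}$ points, \eqref{e.recursion} follows.

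\emph{Step 2: Iteration.} Let $\sigma_k=\theta^k\sigma_0$, $L_{k+1}=L_k/\sigma_{k+1}$ and $\beta_k=\beta(\sigma_k,L_k)$. By \eqref{e.recursion} there is $K\ge1$, independent of $L_0$, with $\beta_{k+1}\le K^{k+1}\beta_k^2$. Equivalently, $K^{k+3}\beta_{k+1}\le(K^{k+2}\beta_k)^2$. Choose $L_0\ge1$ with $K^2\beta_0\le\frac12$. Then
\[\beta_k\le2^{-2^k}\quad\hbox{for all }k.\]
Note also that $\log L_k$ is comparable to $k^2$ for large $k$.

\emph{Step 3: General scales.} Given a large $R$, choose $k$ with $L_k\le R^{1/2}<L_{k+1}$. Then $k$ is comparable to $(\log R)^{1/2}$. So $\sigma_k\ge R^{-1/4}$ for large $R$, and $\beta_k$ decays faster than every power of $R$.

Let $\mathcal N\subset P$ be a $\sigma_k/8$-net with at most $C\sigma_k^{-d}$ points. Consider the event that every point of $\mathcal Z(\sigma_k,L_k)\cap B_{3R}$ is $(p',\sigma_k,L_k)$-good for every $p'\in\mathcal N$. The number of conditions is polynomial in $R$. So this event has probability at least $1-R^{-m}$ for large $R$.

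On this event, Lemma~\ref{l.smooth-glue} applies to every harmonic $\Psi$ with $\nabla\Psi\in P$ and $|D^2\Psi|\le C/R$ in $B_{4R}$. Indeed, $\nabla\Psi$ varies by at most $CR^{-1/2}\le\sigma_k/8$ in a ball of radius $2L_k$. We obtain a barrier in $B_{2R}$ between $(\Psi-CR^{1/2})_+$ and $(\Psi+CR^{1/2})_+$.

Taking $\Psi(y)=p'\cdot y$ with $p'\in P$ shows that $P\subset\cP^\pm$. Taking $\Psi=\Psi_{p,\tau,R}$ with $\tau=c_2\sigma_0$, and using Lemma~\ref{l.shape}, gives the second assertion with $\sigma=c_1\tau/2$.
\end{proof}

\begin{corollary}\label{c.continuity}
The functions $q^\pm$ are continuous.
\end{corollary}

\begin{proof}
Since $\cO^\pm$ lies in the interior of $\cP^\pm$, the function $q^+$ is lower semicontinuous and $q^-$ is upper semicontinuous. The opposite semicontinuity was noted after \eqref{e.qdef}.
\end{proof}

\subsection{The almost sure event}

The following proposition contains all the probabilistic input for Theorems~\ref{t.main} and~\ref{t.local}.

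\begin{proposition}\label{p.event}
There is an event $\Omega_0$ of probability one on which $Q_{\min}\le Q\le Q_{\max}$ and the following holds for both signs.
\begin{enumerate}
\item If $p\ne0$ and $p\notin\cP^\pm$, there is $\eta>0$ with the following property. For every ball $B_r(x)$ and all sufficiently small $\ep$, no barrier $v$ for \eqref{e.ep} in $B_r(x)$ satisfies
\[(p\cdot(y-x)-\eta r)_+\le v(y)\le(p\cdot(y-x)+\eta r)_+\quad\hbox{in }B_r(x).\]
\item If $p\in\cO^\pm$, there is $\sigma>0$ with the following property. For every ball $B_r(x)$ there are $x^\ep\to x$ and $r^\ep\to r$ such that, for all sufficiently small $\ep$, \eqref{e.ep} has a $(p,\sigma)$-cap of radius $r^\ep$ at $x^\ep$.
\end{enumerate}
\end{proposition}

\begin{proof}
If either statement holds for $p$, then it holds for all nearby slopes, with $\eta$ or $\sigma$ halved. By Lindel\"of's theorem it is enough to prove that each holds almost surely for a fixed $p$, with deterministic $\eta$ and $\sigma$.

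(i) Let $\eta_0,\gamma$ be given by Proposition~\ref{p.threshold}, and let $\delta>0$ be small. There are at most $Ck^d$ points $z\in\delta2^k\Z^d$ with $|z|\le k2^k$, and $\sum_kk^d2^{-\gamma k}<\infty$. By the Borel--Cantelli lemma, almost surely $Q(\cdot+z)\notin\cA^\pm(p,\eta_0,2^k)$ for all large $k$ and all such $z$.

Let $\eta=\eta_0/8$, and suppose that $v$ as in (i) exists. Choose $k$ with $2^{k+1}\le r/\ep<2^{k+2}$, and let $z$ be a point of $\delta2^k\Z^d$ closest to $x/\ep$. For small $\ep$ we have $|z|\le k2^k$. If $\delta$ is small in terms of $\eta_0$ and $p$, the function $\ep^{-1}v(\ep(z+\cdot))$ shows that $Q(\cdot+z)\in\cA^\pm(p,\eta_0,2^k)$. This is impossible for small $\ep$.

(ii) By Proposition~\ref{p.caps} and the Borel--Cantelli lemma, almost surely every point of $\Z^d\cap B_{R^2}$ is $(p,\sigma,R)$-good for all large integers $R$. Take $r^\ep=\ep\lfloor r/\ep\rfloor$, let $x^\ep$ be a point of $\ep\Z^d$ closest to $x$, and rescale.
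\end{proof}

\section{Limits of supersolutions and subsolutions}\label{s.local}

This section contains the proof of Theorem~\ref{t.local}. We fix a realization in $\Omega_0$.

\subsection{The effective inequalities}

If a limit violated the effective free boundary condition, we could modify the approximating functions to obtain a flat barrier with a forbidden slope.

\begin{proof}[Proof of Theorem~\ref{t.local}(i)]
By stability, $v$ is a supersolution for $Q_{\max}$ in case $(+)$, and $(v,E)$ is a relaxed subsolution for $Q_{\min}$ in case $(-)$. So if the conclusion fails, there is a test function $\varphi$ touching at a point $x_0$ with
\[v(x_0)=0,\qquad\nabla\varphi(x_0)=\beta n,\qquad\beta>0,\qquad\pm(\beta-q^\pm(n))>0.\]

\emph{Step 1: Blow-up.} In case $(+)$ let $G$ be a small ball in $\{\varphi>0\}$ with $x_0\in\partial G$. In case $(-)$ let $G$ be the exterior of such a ball in $\{\varphi<0\}$. Let $\alpha$ be given by Lemma~\ref{l.expansion}. Comparison with $\varphi$ gives $\pm(\alpha-\beta)\ge0$. Hence $Q_{\min}\le\alpha\le Q_{\max}$ and $\alpha n\notin\cP^\pm$.

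Write $y_n=n\cdot y$ and $V(y)=v_j(x_0+ty)/t$. This is a barrier for the correspondingly rescaled coefficient. Fix a small $\eta>0$. Below, $t$ is small, $j$ is large depending on $t$, and $o(1)$ refers to the limit $j\to\infty$ followed by $t\to0$. By the definition of $\alpha$,
\begin{equation}\label{e.one-sided}
\pm\big(V-\alpha(y_n)_+\big)\ge-o(1)\quad\hbox{in }B_4.
\end{equation}
In case $(-)$ we also have $V=0$ in $B_4\cap\{y_n\le-\eta\}$, because $E\subset\overline G$ near $x_0$.

\emph{Step 2: Harmonic replacement.} Let $O=B_3\cap\{y_n>\eta\}$. Let $\tilde V$ be the continuous function which is harmonic in $O$ and equals $V$ elsewhere. In case $(+)$, $V$ is positive, hence superharmonic, near $\overline O$. In case $(-)$, $V$ is subharmonic. So $\pm(V-\tilde V)\ge0$.

By \eqref{e.one-sided} and the maximum principle, $\pm(\tilde V-\alpha y_n)\ge-o(1)$ in $O$. By the convergence in measure in Lemma~\ref{l.expansion}, $\pm(\tilde V-\alpha y_n)\le o(1)$ at some point of $B_{1/2}(n)$. Harnack's inequality now gives
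\begin{equation}\label{e.two-sided}
\tilde V=\alpha y_n+o(1)\quad\hbox{locally uniformly in }O.
\end{equation}

\emph{Step 3: A flat barrier.} In case $(+)$, $\tilde V$ is a supersolution. Let $K=3\alpha/Q_{\min}$ and define in $B_1$
\[W:=\begin{cases}\tilde V&\hbox{if }y_n\ge2\eta,\\ \min\{\tilde V,\ Q_{\min}(y_n+K\eta)_+\}&\hbox{if }y_n<2\eta.\end{cases}\]
By \eqref{e.two-sided} the minimum equals $\tilde V$ near $\{y_n=2\eta\}$. Hence $W$ is a supersolution.

In case $(-)$ let $\delta=\alpha\eta/(4Q_{\max})$ and define in $B_1$
\[W:=\begin{cases}\tilde V&\hbox{if }y_n\ge\eta+\delta,\\ \max\{\tilde V,\ Q_{\max}(y_n-\eta+\delta)_+\}&\hbox{if }y_n<\eta+\delta.\end{cases}\]
By \eqref{e.two-sided} the maximum equals $\tilde V$ near $\{y_n=\eta+\delta\}$. So $W$ is subharmonic, and it is positive for $y_n>\eta-\delta$. For $y_n<\eta$ it is the maximum of two subsolutions. Hence $W$ is a subsolution.

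In both cases the bounds of Steps 1 and 2 give $\alpha(y_n-C\eta)_+\le W\le\alpha(y_n+C\eta)_+$ in $B_1$, with $C$ independent of $\eta$. We fix $\eta$ small, then fix $t$, and scale back to $B_t(x_0)$. For large $j$ this contradicts Proposition~\ref{p.event}(i) with $p=\alpha n$.
\end{proof}

\subsection{Recovery sequences}

\begin{proof}[Proof of Theorem~\ref{t.local}(ii)]
Let $r>0$ be so small that $D'+B_{3r}\subset\subset D$. Let $\theta$ be close to $1$, with $\pm(1-\theta)>0$. In $D''=D'+B_r$ define
\begin{align*}
(+)\qquad&V(x):=\theta\min_{\overline{B_r(x)}}v,&&O:=\{V>0\};\\
(-)\qquad&V(x):=\theta\max_{\overline{B_r(x)}}v,&&O:=\{x\in D'':\dist(x,E)<r\}.
\end{align*}
Then $V$ and $O$ satisfy the assumptions on them in Lemma~\ref{l.glue}.

\emph{Step 1: A one-sided linear bound.} We claim that for each $x\in\partial O\cap\overline{D'}$ there is $p\in\cO^\pm$ such that, for every $\sigma>0$ and all sufficiently small $t$,
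\begin{equation}\label{e.linear}
\pm\,t^{-1}V(x+ty)\le\pm\,(p\cdot y\pm\sigma/2)_+\quad\hbox{for }y\in B_3.
\end{equation}
Fix a small $\delta>0$. The statements below hold for small $t$, uniformly in $y\in B_3$.

In case $(+)$, $v>0$ in $B_r(x)$ and $v(x_0)=0$ for some $x_0\in\partial B_r(x)$. Apply Lemma~\ref{l.expansion} with $G=B_r(x)$ and $n=(x-x_0)/r$. It gives $\alpha\le q^+(n)$. Let $p=\theta q^+(n)n$.

If $n\cdot y\le-\delta$, then $x+ty\in B_r(x_0)$, so $V(x+ty)=0$. If $n\cdot y>-\delta$, then $x_0+tz\in B_r(x+ty)$ for all $z\in B_{\delta/2}(y+2\delta n)$. These points $z$ lie in a fixed compact subset of $\{n\cdot z>0\}$. By convergence in measure, one of them satisfies $v(x_0+tz)\le t(\alpha\,n\cdot z+\delta)$. Hence $V(x+ty)\le t(p\cdot y+C\delta)$.

In case $(-)$, $B_r(x)\cap E=\emptyset$ and there is $x_0\in E\cap\partial B_r(x)$. Apply Lemma~\ref{l.expansion} to the exterior of $B_r(x)$, with $n=(x_0-x)/r$. It gives $\alpha\ge q^-(n)$. Let $p=\theta q^-(n)n$.

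If $n\cdot y\ge3\delta$, then $x_0+tz\in B_r(x+ty)$ for all $z\in B_{\delta/2}(y-2\delta n)$. One of these points satisfies $v(x_0+tz)\ge t(\alpha\,n\cdot z-\delta)$, so $V(x+ty)\ge t(p\cdot y-C\delta)$. If $n\cdot y<3\delta$, the same bound holds because $V\ge0$.

Taking $\delta$ small in terms of $\sigma$ proves \eqref{e.linear} in both cases.

\emph{Step 2: Covering by caps.} For each $x\in\partial O\cap\overline{D'}$ take $p_x$ from Step 1. Take $\sigma_x$ from Proposition~\ref{p.event}(ii), and then $t_x<r/3$ so that \eqref{e.linear} holds. Finitely many of the balls $B_{\sigma_xt_x/2}(x)$ cover $\partial O\cap\overline{D'}$.

For small $\ep$, Proposition~\ref{p.event}(ii) gives a $(p_x,\sigma_x)$-cap for each of these finitely many points. Its center tends to $x$ and its radius tends to $t_x$. By \eqref{e.linear}, these caps satisfy the hypotheses of Lemma~\ref{l.glue} for small $\ep$. We obtain barriers $W^\ep$ for \eqref{e.ep} in $D'$ with $|W^\ep-V|\le Cr$. In case $(-)$ they also satisfy
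\[E\cap D'\subset\{W^\ep>0\}\subset E+B_{2r}.\]
Since $V\to v$ uniformly in $D'$ as $r\to0$ and $\theta\to1$, a diagonal choice completes the proof.
\end{proof}

\begin{remark}\label{r.effective-caps}
The same proof approximates a relaxed subsolution $(v,E)$ for $q^-$ by true subsolutions for $q^-$, in the same sense. We only need caps for the effective problem. Let $p\in\cO^-$. This set is open by Corollary~\ref{c.continuity}. So for small $\tau$ and every $R$, the gradient of $\Psi_{p,\tau,R}$ lies in $\cO^-$ throughout $B_{2R}$. Then $(\Psi_{p,\tau,R})_+$ is a subsolution for $q^-$, and it is a $(p,c_1\tau)$-cap by Lemma~\ref{l.shape}.
\end{remark}

\section{Hysteresis}\label{s.hysteresis}

In this section we assume $Q_{\min}<Q_{\max}$ and prove Theorem~\ref{t.hysteresis}. Let
\[q_0:=\begin{cases}Q_{\min}&\hbox{in case }(+),\\ Q_{\max}&\hbox{in case }(-),\end{cases}\qquad q_1:=\tfrac12(Q_{\min}+Q_{\max}).\]
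Thus $\pm(q_1-q_0)>0$.

\subsection{Energy minimizers}

For a measurable coefficient $A$ with values in $[Q_{\min},Q_{\max}]$, let $J_A(u)=\int|\nabla u|^2+A^2\one_{\{u>0\}}$. We recall the following facts about non-negative minimizers $u$ of $J_A$.
\begin{enumerate}[label=(M\arabic*)]
\item Minimizers exist, are subharmonic, and are harmonic in $\{u>0\}$. On each compactly contained ball which meets $\{u=0\}$, they satisfy a Lipschitz bound independent of $A$ and of the boundary data. For balls in the domain, $\sup_{B_r(x)}u\ge cr$ if $x\in\overline{\{u>0\}}$. Locally, $|\{u=0\}\cap B_r(x)|\ge cr^d$ if $x\in\partial\{u>0\}$. The constants depend on $A$ only through $Q_{\min}$ and $Q_{\max}$. See \cite[Sections 1--3]{AC}.
\item If $q$ is a constant and $\pm(q-A)\ge0$ in an open set, then $u$ is a barrier for $q$ there. Indeed, $u$ then minimizes $J_q$ among larger (resp.\ smaller) competitors. This implies the viscosity inequality, as in the proof of \cite[Proposition 6.3]{AFS}.
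\item Let $A$ be constant, and suppose that a ball contained in $\{u>0\}$ or in $\{u=0\}$ touches the free boundary at $x$. Then near $x$ the free boundary is smooth, $u$ is $C^1$ up to it, and $|\nabla u|=A$ on it. Indeed, blow-ups at $x$ are homogeneous minimizers \cite{W} whose positivity set contains, or is contained in, a half-space. They are therefore half-plane solutions, and the flatness theorem of \cite{AC} applies.
\end{enumerate}

\subsection{A breakable inclusion}

For $0<\phi<|q_1^2-q_0^2||B_1|$ and $0\le m\le|B_1|$, define $e(m):=\min\{e_0(m),e_1(m)\}$, where
\begin{align*}
(+)\qquad&e_0(m)=q_0^2m+\phi,&&e_1(m)=q_1^2m;\\
(-)\qquad&e_0(m)=q_0^2m,&&e_1(m)=q_1^2m+(q_0^2-q_1^2)|B_1|-\phi.
\end{align*}
Then
\begin{equation}\label{e.fee}
e\ge0,\qquad e(0)=0,\qquad e(|B_1|)=q_0^2|B_1|\pm\phi,\qquad|e(m)-q_0^2m|\le\phi.
\end{equation}
One can think of $B_1$ as an inclusion with coefficient $q_1$, which can be removed for the fee $\phi$. The next lemma says that, if the fee is small, the inclusion is removed before the free boundary enters it. Write $m(u)=|\{u>0\}\cap B_1|$.

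\begin{lemma}\label{l.inclusion}
If $\phi$ is sufficiently small, the following holds. Let $u\ge0$ minimize
\[\int_{B_2}|\nabla u|^2+q_0^2\,\big|\{u>0\}\cap(B_2\setminus B_1)\big|+e(m(u))\]
among functions in $H^1(B_2)$ with the same trace. If $e(m(u))=e_1(m(u))$, then $\partial\{u>0\}\cap B_1=\emptyset$.
\end{lemma}

\begin{proof}
Suppose not. Then there are $\phi_k\to0$, corresponding minimizers $u_k$, and points $x_k\in\partial\{u_k>0\}\cap B_1$. Since $e\le e_1$ with equality at $m(u_k)$, each $u_k$ minimizes $J_A$, where $A=q_1$ in $B_1$ and $A=q_0$ outside. By (M2), $u_k$ is both a supersolution and a subsolution for $q_1$ in $B_1$.

By (M1), a subsequence converges locally uniformly in $B_2$, with locally bounded gradients, to a function $u_\infty$. By \eqref{e.fee}, $u_k$ minimizes $J_{q_0}$ up to an error $2\phi_k$. The cut-off argument of \cite[Lemma 5.4]{AC} then shows that $u_\infty$ minimizes $J_{q_0}$ in every smaller ball. Let $\beta=\frac12(q_0+q_1)$.

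\emph{Case $(+)$.} The inequality $e_1\le e_0$ at $m(u_k)$ gives $m(u_k)\to0$. So $u_\infty=0$ in $B_1$. By non-degeneracy, $u_k$ vanishes on any given compact subset of $B_1$ for large $k$. Put $t=|x|-1$. By (M3), applied at the points of $\partial B_1\cap\partial\{u_\infty>0\}$, we have $u_\infty\le(q_0+o(1))t$ uniformly as $t\downarrow0$.

Let $\psi=\beta(t-dt^2)$. For small $r$ we have $\Delta\psi<0$ and $|\nabla\psi|<q_1$ in $\{|t|\le r\}$, and $u_\infty<\psi$ on $\{t=r\}$. Let $\tau$ be the maximum of $u_k-\psi$ over $\overline{\{u_k>0\}}\cap\{|t|\le r\}$. For large $k$ this set contains $x_k$, so $\tau>0$. Moreover the maximum is attained at a point $x$ with $|t|<r$.

Since $\Delta\psi<0$ and $u_k$ is harmonic where it is positive, $u_k(x)=0$. Then $\psi(x)=-\tau<0$, so $x\in B_1$. The test function $\psi+\tau$ contradicts the subsolution property for $q_1$.

\emph{Case $(-)$.} Now $|\{u_k=0\}\cap B_1|\to0$. By the density estimate, $u_k>0$ on any given compact subset of $B_1$ for large $k$. By non-degeneracy and Harnack's inequality, $u_\infty>0$ in $B_1$. Put $t=1-|x|$. By (M3), $u_\infty\ge(q_0-o(1))t$ uniformly as $t\downarrow0$.

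Let $\psi=\beta(t+dt^2)$. For small $r$ we have $\Delta\psi>0$ and $|\nabla\psi|>q_1$ in $\{0\le t\le r\}$, and $u_\infty>\psi$ on $\{t=r\}$. For large $k$, the maximum $\tau$ of $\psi-u_k$ over $\{0\le t\le r\}$ is at least $\psi(x_k)>0$. It is attained where $0<t<r$. The test function $\psi-\tau$ contradicts the supersolution property for $q_1$ in $B_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.hysteresis}}

Fix $\phi$ as in Lemma~\ref{l.inclusion}. The lemma shows that only the surface of the inclusion acts on the free boundary. So a thin shell of defects, whose volume is negligible, can play the role of the whole inclusion.

\emph{Step 1: Shells.} Let $R$ be large. Call a site $z\in5R\Z^d$ \emph{special} if
\begin{equation}\label{e.special}
\pm(Q-q_1)\ge0\hbox{ on }\partial B_R(z)\qquad\hbox{and}\qquad\int_{B_{2R}(z)}|Q^2-q_0^2|\le\tfrac12\phi R^d.
\end{equation}
We claim that this has positive probability. Let $\bar M$ be the $\mu$-essential supremum of $\max\rho$, so that $\{Q_{\min},Q_{\max}\}=\{F(0),F(\bar M)\}$. On any bounded set, the event $M\equiv0$ has positive probability. So does the event that $M>\bar M-\delta$ everywhere on the set, for any $\delta>0$, since finitely many well placed defects ensure it.

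Consequently each of the following two events has positive probability: the first condition in \eqref{e.special}, and the bound $|Q^2-q_0^2|\le\phi/(4|B_2|)$ at all points of $B_{2R}(z)$ at distance at least $3$ from $\partial B_R(z)$. These events are independent. The remaining shell contributes at most $CR^{d-1}$ to the integral in \eqref{e.special}. This proves the claim for large $R$, which we now fix.

Let $\tilde Q=q_0$ on the balls $B_{2R}(z)$ with $z$ special, and $\tilde Q=Q$ elsewhere. Then $\pm(Q-\tilde Q)\ge0$. Define
\[f:=\tilde Q^2\pm\frac\phi{|B_1|}\sum_{z\ \mathrm{special}}\one_{B_R(z)}.\]
This field is positive, bounded, $5R\Z^d$-stationary and has finite range of dependence. By the ergodic theorem, almost surely $f(L\,\cdot)$ converges weakly-$*$ in $L^\infty$, as $L\to\infty$, to its mean. We denote this mean by $\alpha^2$, with $\alpha>0$. By \eqref{e.special},
\begin{equation}\label{e.gain}
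\pm\big(\alpha^2-\EE\,Q(0)^2\big)\ge\frac{\phi}{2\cdot5^d}\,\PP(0\hbox{ is special})>0.
\end{equation}
Fix a realization in $\Omega_0$ for which this convergence holds, and fix $n\in S^{d-1}$. We will show that $\pm(q^\pm(n)-\alpha)\ge0$. Since $\alpha$ does not depend on $n$, this and \eqref{e.gain} prove the theorem.

\emph{Step 2: A modified energy.} Let $\mathcal S$ be the set of special sites $z$ with $B_{2R}(z)\subset B_L$, and let $Z=\bigcup_{z\in\mathcal S}B_R(z)$. Consider
\[\mathcal E_L(u):=\int_{B_L}|\nabla u|^2+\int_{B_L\setminus Z}\tilde Q^2\one_{\{u>0\}}+\sum_{z\in\mathcal S}R^d\,e\big(R^{-d}|\{u>0\}\cap B_R(z)|\big).\]
This is the minimum of finitely many functionals of the form $J_A+\hbox{const}$, one for each choice of a branch $e_0$ or $e_1$ at each site. So it has a minimizer $u_L\ge0$ with boundary values $\alpha(n\cdot x)_+$. At each site choose a branch which attains the minimum for $u_L$. Then $u_L$ minimizes $J_A$, where $A=q_1$ in the balls $B_R(z)$ with branch $e_1$, and $A=\tilde Q$ elsewhere.

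We claim that $u_L$ is a barrier for $Q$ in $B_L$. Only free boundary points $x$ need to be checked. By Lemma~\ref{l.inclusion}, applied to $R^{-1}u_L(z+R\,\cdot)$, the point $x$ does not lie in an open ball $B_R(z)$ with branch $e_1$. If it lies on the boundary of such a ball, then $\pm(Q(x)-q_1)\ge0$ by \eqref{e.special}. Also $\pm(Q-\tilde Q)\ge0$ everywhere. So, for every $\delta>0$, we have $\pm(Q(x)-A)\ge-\delta$ in a neighborhood of $x$. Now (M2) gives the free boundary inequality at $x$ with the constant $Q(x)\pm\delta$. Letting $\delta\to0$ proves the claim.

\emph{Step 3: The macroscopic slope.} Let $U_L(x)=L^{-1}u_L(Lx)$ in $B_1$, and let $\ell(x)=\alpha(n\cdot x)_+$. Along a sequence $L\to\infty$, $U_L$ converges weakly in $H^1(B_1)$ and locally uniformly to a function $U_\infty$ with the same trace as $\ell$.

Divide space into cubes of side $5R$ centered at the sites. By \eqref{e.fee}, the volume terms of $\mathcal E_L(u)$ are non-negative. They vanish on cubes where $u=0$, and they equal $\int f$ on cubes contained in $\{u>0\}\cap B_L$. Applying this on compact subsets of $\{U_\infty>0\}$, and then to the competitor $\ell$, we get
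\[J_\alpha(U_\infty)\le\liminf L^{-d}\mathcal E_L(u_L)\le\lim L^{-d}\mathcal E_L(\ell)=J_\alpha(\ell),\]
where $J_\alpha$ is taken over $B_1$. On the other hand, for every non-negative $w\in H^1(B_1)$,
\[J_\alpha(w)=\int_{B_1}\big|\nabla w-\alpha n\one_{\{w>0\}}\big|^2+2\alpha\int_{B_1}n\cdot\nabla w.\]
The last term depends only on the trace of $w$, and the first vanishes for $w=\ell$. Hence $\nabla U_\infty=\alpha n\one_{\{U_\infty>0\}}$. So $U_\infty$ is a function of $n\cdot x$, and the boundary values give $U_\infty=\ell$.

By non-degeneracy, $\limsup^*\{U_L>0\}=\{n\cdot x\ge0\}\cap B_1$. By Step 2, $U_L$ is a barrier for \eqref{e.ep} with $\ep=1/L$. We apply Theorem~\ref{t.local}(i) and test the limit with $\beta\,n\cdot x\pm(n\cdot x)^2$, where $\beta>0$ and $\pm(\alpha-\beta)>0$. Letting $\beta\to\alpha$ gives $\pm(q^\pm(n)-\alpha)\ge0$. \qed

\section{Proof of the main theorem}\label{s.conclusion}

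The functions $q^\pm$ are defined in \eqref{e.qdef} and are continuous by Corollary~\ref{c.continuity}. Fix a realization in $\Omega_0$. To deduce Theorem~\ref{t.main} from Theorem~\ref{t.local}, it remains to deal with the fixed boundary. Let $N_r=\{x\in\overline U:\dist(x,\partial U)\le r\}$.

\emph{Step 1: Compactness.} We claim that the family $\{u_a^\ep:\ep>0,\ a\in I\}$ is bounded and equicontinuous on $\overline U$. By the interior Lipschitz bound of Section~\ref{s.perron}, it suffices to trap $u_a^\ep$ between two equicontinuous families which equal $g+a$ on $\partial U$.

In case $(+)$, $u_a^\ep$ lies between $g+a$ and the harmonic extension of $(g+a)|_{\partial U}$. In case $(-)$, let $w_a$ be harmonic in the interior of $N_r$, equal to $g+a$ on $\partial U$, and equal to zero on $\{\dist(\cdot,\partial U)\ge r\}$. For small $r$ its slope on the free boundary is at least $c/r\ge Q_{\max}$. So $w_a$ is a subsolution for $Q_{\max}$. Also $w_a\le(g+a)_+$, since $g+a$ is positive and superharmonic in $N_r$. Hence $w_a\le u_a^\ep\le(g+a)_+$, and the claim follows.

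\emph{Step 2: Recovery up to the boundary.} Let $v\in C(\overline U)$ be positive on $\partial U$. Suppose that $v$ is a supersolution for $q^+$ in $U$, or that $(v,E)$ is a relaxed subsolution for $q^-$ in $U$. We claim that, for every small $\delta>0$ and all sufficiently small $\ep$, there is a barrier $v^\ep\in C(\overline U)$ for \eqref{e.ep} in $U$ with
\begin{equation}\label{e.global}
|v^\ep-v|\le2\delta,\qquad\hbox{and in case }(-)\qquad\{v^\ep>0\}\subset E+B_\delta.
\end{equation}

Choose $r$ small with $v>0$ on $N_r$, and let $2\delta<\min_{N_r}v$. Let $\zeta$ be harmonic in the interior of $N_r$, with $\zeta=-2$ on $\partial U$ and $\zeta=2$ on $\{\dist(\cdot,\partial U)=r\}$. Choose $r'<r/2$ with $\zeta<-1$ on $N_{2r'}$. For small $\ep$, Theorem~\ref{t.local}(ii) gives barriers $W^\ep$ in $D'=U\setminus N_{r'}$ with $|W^\ep-v|<\delta$. In case $(-)$ they also satisfy $\{W^\ep>0\}\subset E+B_\delta$.

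Define $v^\ep=W^\ep$ in $U\setminus N_r$ and $v^\ep=v\pm\delta\zeta$ on $N_{r'}$. In the region between, let $v^\ep$ be the minimum of these two functions in case $(+)$, and their maximum in case $(-)$. The definitions agree near both interfaces. The function $v\pm\delta\zeta$ is positive and superharmonic (resp.\ subharmonic) in the collar, so it is a barrier there for every coefficient. This proves the claim.

By Remark~\ref{r.effective-caps}, in case $(-)$ there is also a true subsolution for $q^-$ which satisfies \eqref{e.global}. We record two consequences of \eqref{e.global}, with $C$ depending only on $g$ and $U$:
\begin{equation}\label{e.classes}
\begin{aligned}
(+)\qquad&v\ge(g+b)_+&&\Longrightarrow\quad v^\ep\ge(g+b-2\delta)_+;\\
(-)\qquad&v\le(g+b)_+,\ \ E\subset\{g+b\ge0\}&&\Longrightarrow\quad v^\ep\le(g+b+C\delta)_+.
\end{aligned}
\end{equation}

\emph{Step 3: Proof of (i).} Let $\bar u_a$ be the uniform limit of $u_a^{\ep_j}$, where $\ep_j\to0$, and let $b<a<c$ belong to $I$.

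In case $(+)$, Theorem~\ref{t.local}(i) shows that $\bar u_a$ is a supersolution for $q^+$ above $g+a$. So $\bar u_a\ge u_a\ge u_b$. Next let $v$ be any competitor in the definition of $u_c$. By \eqref{e.classes}, for small $\delta$ the function $v^\ep$ is a competitor for $u_a^\ep$. Hence $\bar u_a\le v+2\delta$. Letting $\delta\to0$ and taking the infimum over $v$ gives $\bar u_a\le u_c$.

In case $(-)$, let $v$ be any competitor in the definition of $u_b$. Replacing $v$ by $\max(v,w_b)$, we may assume that it is positive on $\partial U$. By \eqref{e.classes}, for small $\delta$ the function $v^\ep$ is a competitor for $u_a^\ep$. This gives $\bar u_a\ge u_b$.

For the other inequality, Theorem~\ref{t.local}(i) shows that $(\bar u_a,E)$ is a relaxed subsolution for $q^-$, where $E=\limsup^*\{u_a^{\ep_j}>0\}\subset\{g+a\ge0\}$. By Step 2 there is a true subsolution for $q^-$ within $2\delta$ of $\bar u_a$. For small $\delta$ it lies below $(g+c)_+$, by \eqref{e.classes}. Hence $\bar u_a\le u_c$.

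\emph{Step 4: Proof of (ii).} The functions $u_a$ are deterministic, bounded, semicontinuous in $x$, and nondecreasing in $a$. So $a\mapsto\int_Uu_a$ is continuous outside a deterministic countable set. Let $a$ be a point of continuity.

Given any sequence $\ep_j\to0$, pass to a subsequence along which $u_b^{\ep_j}\to\bar u_b$ uniformly for $b=a$ and for all rational $b\in I$. For rational $b<a<c$, both $u_a$ and $\bar u_a$ lie between $\bar u_b$ and $\bar u_c$. This follows from Step 3 and from the monotonicity of $u_a^\ep$ in $a$. Step 3 also gives
\[\int_U(\bar u_c-\bar u_b)\le\int_U(u_{c'}-u_{b'})\quad\hbox{for }b'<b\hbox{ and }c'>c.\]
So $\bar u_c-\bar u_b\to0$ in $L^1(U)$ as $b,c\to a$. By Step 1 the convergence is uniform on $\overline U$. Therefore $\bar u_a=u_a$. Since the sequence $\ep_j$ was arbitrary, $u_a^\ep\to u_a$ uniformly. \qed

\appendix

\section{Proof of Lemma~\ref{l.expansion}}\label{s.appendix}

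If $\alpha>\beta>A(x_0,n)$ in case (i), then $\beta h+h^2$ touches $v$ from below at $x_0$. If $\alpha<\beta<A(x_0,n)$ in case (ii), then $\beta h-h^2$ touches $v|_E$ from above at $x_0$. Since $\Delta(h^2)=2$ at $x_0$, both are impossible. In case (ii), $v$ is subharmonic and vanishes on $\partial G$ near $x_0$. It is thus bounded in $G$ near $x_0$ by a harmonic function which vanishes on $\partial G$. Such a function is at most $Ch$ near $x_0$, so $\alpha<\infty$.

Let $w=v-\alpha h$ in case (i) and $w=\alpha h-v$ in case (ii). Then $w$ is superharmonic in $G$ near $x_0$, and
\begin{equation}\label{e.liminf}
\liminf_{G\ni y\to x_0}w/h=0.
\end{equation}
In particular, the negative part of $w(x_0+ty)/t$ tends to zero locally uniformly in $\{n\cdot y>0\}$.

Suppose that the positive part does not tend to zero in measure. Then there are a compact set $K\subset\{n\cdot y>0\}$, a number $\kappa>0$ and a sequence $t_k\to0$ such that
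\[\big|\{y\in K:w(x_0+t_ky)\ge\kappa t_k\}\big|\ge\kappa.\]
Let $\delta>0$. By \eqref{e.liminf}, the superharmonic function $w+\delta h$ is non-negative in $G$ near $x_0$. The rescaled domains $(G-x_0)/t_k$ converge smoothly to a half-space. So the weak Harnack inequality and the Hopf barrier give, for large $k$,
\[w+\delta h\ge c\,h\quad\hbox{in }G\cap B_{t_k}(x_0),\]
where $c>0$ depends only on $d$, $K$ and $\kappa$. For $\delta<c$ this contradicts \eqref{e.liminf}. Since $h(x_0+ty)/t\to n\cdot y$, the lemma follows. \qed

\end{document}
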